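# The theta diffeomorphism of the 4-sphere is exotic, and $\pi_5(\mathrm{Top}(4)/O(4))\neq 0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a homomorphism $\pi_5(\mathrm{Top}(4)/O(4))\to\mathbb Z/2$ and show that it detects Watanabe's theta-graph diffeomorphism of $S^4$. This diffeomorphism therefore generates a $\mathbb Z/2$ direct summand of $\pi_0\mathrm{Diff}^+(S^4)$. It remains exotic on the 4-torus and on every closed oriented nonpositively curved 4-manifold. We also show that $\mathrm{Diff}_\partial(X)\to\mathrm{Homeo}_\partial(X)$ fails to be 1-connected for every compact oriented smooth 4-manifold $X$. The invariant is a framed bordism class in a two-point configuration space, and its value on the theta graph is $\nu^2\in\pi_6^s$.

## 1. Introduction

A diffeomorphism is *exotic* if it is topologically but not smoothly isotopic to the identity. We identify the abelian groups
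$$\pi_0\mathrm{Diff}_c(\mathbb R^4)=\pi_0\mathrm{Diff}_\partial(D^4)=\pi_0\mathrm{Diff}^+(S^4).$$
By the Alexander trick, every nonzero element is exotic. Let $\theta$ be the element obtained by Watanabe's surgery along the theta graph.

### Previous results

Watanabe [W1] used graph surgery to find nonzero higher homotopy groups of $\mathrm{Diff}_\partial(D^4)$. Budney–Gabai [BG] and Watanabe [W2] found nontrivial mapping classes of manifolds such as $S^1\times D^3$, using barbells and theta graphs that wind around the fundamental group. Their invariants do not detect $\theta$ itself. The best related results are the following.

* The class $\theta$ has order at most two. It equals the basic barbell diffeomorphism and the basic Montesinos twin twist (Gay–Hartman [GayH], Kosanović [Ko], Gay [Gay]).
* Gabai, Gay and Hartman [GGH] announced an exotic diffeomorphism of $S^4$, to be detected by pseudo-isotopy theory. Gabai and Hartman [GabH] showed that their candidate is $\theta$. The proof of nontriviality is deferred to a sequel which, to our knowledge, has not appeared.
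* Kang, Park and Taniguchi [KPT] proved that $\pi_0\mathrm{Diff}^+(S^4)\ne0$. They use a Seiberg–Witten homomorphism $\mathfrak{LM}$ to $\mathbb Z/2$, which is nonzero on a certain involution and **vanishes on $\theta$**.
* The map $\mathrm{Top}(4)/O(4)\to\mathrm{Top}/O$ is 5-connected [FQ, GGHKP]. This does not determine $\pi_5(\mathrm{Top}(4)/O(4))$. Lin and Xie [LX] found rational classes in higher degrees, and showed that $\mathrm{Diff}\to\mathrm{Homeo}$ is not 2-connected for any compact orientable smooth 4-manifold.
* Konno, Lin, Mukherjee and Muñoz-Echániz [KLMM] gave the first exotic diffeomorphisms of closed aspherical 4-manifolds. Their manifolds come from the Davis reflection construction.

### New results

Let $\mathcal D\colon\pi_0\mathrm{Diff}_c(\mathbb R^4)\to\pi_5(\mathrm{Top}(4)/O(4))$ be the homomorphism of smoothing theory, recalled in §2.1.

**Theorem A.** *There is a homomorphism $\mu\colon\pi_5(\mathrm{Top}(4)/O(4))\to\mathbb Z/2$ with $\mu(\mathcal D\theta)\neq0$. Hence $\theta$ is exotic, and it generates a $\mathbb Z/2$ direct summand of both $\pi_0\mathrm{Diff}^+(S^4)$ and $\pi_5(\mathrm{Top}(4)/O(4))$.*

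This proves the announced nontriviality of $\theta$ by an independent method. The statement about $\mathrm{Top}(4)/O(4)$ is stronger, and it is what yields Theorems B and C.

**Corollary.** *The map $\mathrm{Top}(4)/O(4)\to\mathrm{Top}/O$ is not 6-connected. The group $\pi_0\mathrm{Diff}^+(S^4)$ has a direct summand $\mathbb Z/2\oplus\mathbb Z/2$.*

Indeed, $\pi_5(\mathrm{Top}/O)=0$, and $(\mu\mathcal D,\mathfrak{LM})$ is an isomorphism on the subgroup generated by $\theta$ and the involution of [KPT].

For a connected oriented smooth 4-manifold $X$, let $\theta_X$ be $\theta$ implanted in a ball.

**Theorem B.** *For every compact connected oriented smooth 4-manifold $X$, the Alexander isotopy from the identity to $\theta_X$ is nontrivial in $\pi_1(\mathrm{Homeo}_\partial X,\mathrm{Diff}_\partial X)$. Thus either $\theta_X$ is exotic, or $\pi_1\mathrm{Diff}_\partial X\to\pi_1\mathrm{Homeo}_\partial X$ is not onto.*

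**Theorem C.** *If $X$ is closed, connected, oriented and of nonpositive sectional curvature, then $\theta_X$ is exotic. This includes $T^4$, products of closed oriented surfaces of positive genus, and closed oriented real or complex hyperbolic 4-manifolds.*

### Method

We study a diffeomorphism $f$ through the antisymmetric map $f(x)-f(y)$, as in Haefliger's embedding theory [Ha]. Comparing dimensions four and five produces a framed 6-manifold of unordered pairs of points. Its bordism class is an invariant because $\nu^2$ does not desuspend to $S^3$.

We evaluate it by the cancellation method of Kuperberg–Thurston [KT], also used in [W2]. Their propagator, near the graph, is a sum of three differential forms, one for each edge. Ours is a quaternionic product of three maps to $S^3$. This product is the source of $\nu^2$.

### Results used

Besides standard homotopy theory and differential topology, we use the following.

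**(H1)** [To] We have $\pi_4^s=\pi_5^s=0$ and $\pi_6^s=\mathbb Z/2\{\nu^2\}$, where $\nu\in\pi_3^s$ is the Hopf construction on quaternion multiplication. Let $\omega\in\pi_6(S^3)$ be the $J$-image of a generator of $\pi_3SO(3)$. Then $\pi_7(S^3)=\mathbb Z/2\{\omega\eta\}$, $\pi_8(S^3)=\mathbb Z/2\{\omega\eta^2\}$ and $\pi_9(S^3)=\mathbb Z/3$.

**(H2)** [KS, Essay V; Ce; KM] For $k=5,6$, the group $\pi_k(\mathrm{Top}(5)/O(5))$ is the group of homotopy $k$-spheres, which is zero.

**(H3)** [Ko, §1, building on GayH] Surger $S^4$ along an unknotted 2-sphere, obtaining $S^1\times S^3$ with a framed circle. A loop of framed circles based there gives a mapping class of $S^4$, by isotopy extension and reversing the surgery. Every such class is $0$ or $\theta$, and $2\theta=0$.

**(H4)** [FQ, Theorem 8.7A; GGHKP] For $k\le4$, the group $\pi_k(\mathrm{Top}(4)/O(4))$ is $\mathbb Z/2$ if $k=3$ and zero otherwise. This is needed only in §6.

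We identify $\mathbb R^4$ with the quaternions. Spaces of self-maps are based at the identity. Signs play no role in $\pi_6^s$.

## 2. The invariant

### 2.1 Derivatives

Let $G_n=GL_n(\mathbb R)$, and let $T_n\simeq\mathrm{Top}(n)$ be the group of homeomorphisms of $\mathbb R^n$ fixing $0$. We stabilize by $g\mapsto g\times\mathrm{id}$.

For a diffeomorphism $f$ of $\mathbb R^n$ with bounded displacement, define $\mathcal Df(m,r)\in T_n$ by
$$\mathcal Df(m,r)(v)=\frac{f(m+rv)-f(m)}{r},\qquad m\in\mathbb R^n,\ 0<r<\infty .$$
This extends continuously by $df_m$ at $r=0$ and by the identity at $r=\infty$.

If $f\in\mathrm{Diff}_c(\mathbb R^4)$, it extends further to the cube $[-\infty,\infty]^4\times[0,\infty]$, and is the identity on all faces except $r=0$. This defines
$$\mathcal D[f]\in\pi_5(T_4,G_4)=\pi_5(\mathrm{Top}(4)/O(4)).$$
The chain rule $\mathcal D(fg)(m,r)=\mathcal Df(g(m),r)\circ\mathcal Dg(m,r)$ shows that $\mathcal D$ is a homomorphism.

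Write $h$ for the last coordinate of $\mathbb R^5=\mathbb R^4\times\mathbb R$. Let $\mathcal P$ be the group of diffeomorphisms $F$ of $\mathbb R^5$ that have the form $f\times\mathrm{id}$ on $\{h\le0\}$ and are the identity outside a set $(\text{compact})\times(-\infty,c]$. We call $f$ the *end* of $F$.

For $F\in\mathcal P$, the map $\mathcal DF$ extends to $[-\infty,\infty]^5\times[0,\infty]$. It equals $\mathcal Df$ on the face $h=-\infty$, lies in $G_5$ on the face $r=0$, and is the identity on the other faces. It therefore defines a class in the triad group $\pi_6(T_5;T_4,G_5)$.

For a triad $(X;A,B)$ with $C=A\cap B$, there is an exact sequence
$$\pi_6(B,C)\to\pi_6(X,A)\to\pi_6(X;A,B)\to\pi_5(B,C)\to\pi_5(X,A),\tag{2.1}$$
and another with $A$ and $B$ interchanged. By (H2) we obtain an isomorphism
$$\pi_6(T_5;T_4,G_5)\cong\pi_5(T_4,G_4),\qquad [\mathcal DF]\mapsto\pm\mathcal D[f].\tag{2.2}$$

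### 2.2 Odd maps and their index

Let $V_n$ be the vector space of continuous odd maps $\mathbb R^n\to\mathbb R^n$, with the compact-open topology. Let $K_n\subset V_n$ consist of those vanishing only at $0$. The map
$$\mathrm{odd}\colon T_n\to K_n,\qquad \mathrm{odd}(g)(v)=\tfrac12\bigl(g(v)-g(-v)\bigr),$$
is the identity on $G_n$ and commutes with stabilization.

Put $P_n=(\mathbb R^n\setminus0)/\pm1$. For $g\in K_n$, the formula
$$X_g(rv)=r^{-1}g(v)+rv\qquad(|v|=1,\ r>0)$$
defines a vector field on $P_n$ whose length tends to infinity at both ends.

Embed $P_n$ in some $\mathbb R^N$, with normal bundle $\mathfrak n$, and make the trivialization of $\mathfrak n\oplus TP_n$ isometric. Then $(x,w)\mapsto(w,X_g(x))$ gives a proper map $\mathfrak n\to\mathbb R^N$. Composing with the Pontryagin–Thom collapse defines the parametrized index
$$\mathrm{ind}\colon K_n\to QS^0=\Omega^\infty\Sigma^\infty S^0 .$$
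This is a version of the construction of Becker and Schultz [BS].

Let $\xi_n=T\mathbb{RP}^{n-1}\oplus\mathbb R$, the sum of $n$ tautological line bundles. An odd map restricts on the unit sphere to a section of $\xi_n$.

**Lemma 2.1.**

(a) *Let $S\colon(D^{k+1},S^k)\to(V_n,K_n)$. Up to sign, $\mathrm{ind}_*[\partial S]\in\pi_k^s$ is the class of the transverse zero set of $S$ in $D^{k+1}\times\mathbb{RP}^{n-1}$, framed by cancelling $\xi_n$.*

(b) *There is a homotopy commutative square, whose right side is stabilization:*
$$\begin{array}{ccc}\Omega^4K_4&\longrightarrow&\Omega^7S^3\\ \downarrow&&\downarrow\\ \Omega^4K_5&\xrightarrow{\ \mathrm{ind}\ }&\Omega^4QS^0=\Omega^7QS^3 .\end{array}$$

*Proof.* (a) Since $V_n$ is convex, we may take $S$ to be the linear cone on $\partial S$ with vertex the identity. After reparametrizing the cone coordinate, this section is a positive multiple of the family $X_g$. The claim is then the Pontryagin–Thom construction.

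(b) The field $X_{g\times\mathrm{id}}$ restricts to $X_g$ on $P_4\subset P_5$, and its last coordinate is $(1+r^{-2})h$. So its zeros lie in $P_4$. Near $P_4$ it deforms, continuously in $g$ and without new zeros, to the sum of $X_g$ and the outward normal field. This does not change the index. Hence the index on $K_5$ restricts up to homotopy to the index on $K_4$.

Frame $TP_4$ at the point $rv$ by $w\mapsto wv^{-1}$. Deform $g$ to have unit length on $S^3$. Then $X_g$ becomes $r^{-1}\bar g[v]+r$, where
$$\bar g\colon\mathbb{RP}^3_+\to(S^3,1),\qquad\bar g[v]=g(v)v^{-1}.$$
The proper map $(r,q)\mapsto r^{-1}q+r$ induces a map $\Sigma S^3\to S^4/[2,\infty]\simeq S^4$ of degree $\pm1$. Thus, up to a homotopy continuous in $g$,
$$\mathrm{ind}(g)=\Sigma\bar g\circ c,$$
where $c\colon S^4\to\Sigma(\mathbb{RP}^3_+)$ is the stable collapse map of the framed manifold $P_4$.

The space $S^4\wedge\mathbb{RP}^3_+$ is 3-connected. By Freudenthal's theorem, $c$ is represented by an actual map $c'\colon S^7\to S^4\wedge\mathbb{RP}^3_+$. An element of $\Omega^4K_4$ gives a map $S^4\wedge\mathbb{RP}^3_+\to S^3$, and precomposition with $c'$ defines the top arrow. ∎

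### 2.3 Definition of $\mu$

**Proposition 2.2.** *There is a homomorphism $\mu\colon\pi_6(K_5;K_4,G_5)\to\pi_6^s$ whose composite with $\pi_6K_5\to\pi_6(K_5;K_4,G_5)$ is $\mathrm{ind}_*$.*

*Proof.* Let $\Phi$ be the homotopy fibre of $S^3\to QS^3$. By (H1), $\pi_7\Phi\cong\pi_7S^3$, and there is an exact sequence
$$0\to\pi_6^s\to\pi_8\Phi\to\pi_8S^3\to0 .$$
The subgroup $(\pi_7\Phi)\circ\eta$ maps isomorphically onto $\pi_8S^3$. So $\pi_8\Phi$ retracts onto $\pi_6^s$.

Taking vertical homotopy fibres in Lemma 2.1(b) gives a homomorphism $\pi_6(K_5,K_4)\to\pi_8\Phi$. Following it by the retraction, we get
$$\varphi\colon\pi_6(K_5,K_4)\to\pi_6^s,$$
which restricts to $\mathrm{ind}_*$ on $\pi_6K_5$.

Next, send $g\in K_4$ to the based self-map of $S^3$ obtained by normalizing $v\mapsto g(1)^{-1}g(v)$. This gives homomorphisms
$$\partial'\colon\pi_{k+1}(K_5,K_4)\to\pi_kK_4\to\pi_{k+3}S^3$$
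that vanish on $\pi_{k+1}K_5$.

We have $\pi_*(G_5,G_4)=\pi_*S^4$. The boundary of a generator of $\pi_4S^4$ is the clutching function $q\mapsto(v\mapsto qvq)$ of $TS^4$. Our map sends it to $q\mapsto(v\mapsto q^{-1}vq)$, which represents $\pm\omega$. Hence $\partial'$ sends the generators of $\pi_5S^4=\mathbb Z/2$ and $\pi_6S^4=\mathbb Z/2$ to $\omega\eta$ and $\omega\eta^2$. Both are nonzero.

The first fact and (2.1) show that
$$\pi_6(K_5;K_4,G_5)=\pi_6(K_5,K_4)/\pi_6(G_5,G_4).$$
Identify $\pi_8S^3=\mathbb Z/2=\pi_6^s$. By the second fact, one of $\varphi$ and $\varphi+\partial'$ vanishes on $\pi_6(G_5,G_4)$. Let $\mu$ be that one. ∎

We also write $\mu$ for the homomorphism on $\pi_5(\mathrm{Top}(4)/O(4))$ obtained through (2.2) and the map $\mathrm{odd}$.

## 3. A geometric formula for $\mu$

A *difference map* on a smooth $n$-manifold $M$ is a continuous map $s\colon M\times M\to\mathbb R^n$ with $s(y,x)=-s(x,y)$ and
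$$s(x,y)=\tau_y(x-y)+o(|x-y|)$$
locally uniformly in charts, for some continuous framing $\tau\colon TM\to\mathbb R^n$. It is *nonsingular* if it vanishes only on the diagonal. The *standard* difference map on $\mathbb R^n$ is $x-y$.

A difference map $s$ on $\mathbb R^5$ is *admissible* if:

1. $s((x,h),(y,h'))=(\sigma(x,y),h-h')$ for $h,h'\le0$, where $\sigma$ is a nonsingular difference map on $\mathbb R^4$, called the *end* of $s$;
2. $s(x,y)=x-y$ when both points lie outside some set $(\text{compact})\times(-\infty,c]$;
3. $s(x,y)-(x-y)$ is bounded.

In families we require $\tau$ to vary continuously and all conditions to hold uniformly.

For a fixed end and framing, the admissible maps form a convex set. The zero set of an admissible map off the diagonal is compact: by (3) the two points of a zero are a bounded distance apart, and then (1) and (2) exclude zeros near infinity.

Admissibility is invariant under $\mathcal P$. It therefore makes sense fibrewise on a bundle $W\to S^1$ with fibre $\mathbb R^5$ and structure group $\mathcal P$.

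Let $s$ be such a fibrewise difference map. Consider the 11-manifold of unordered pairs of distinct points in a fibre of $W$. Let $\xi$ be five copies of the line bundle associated with ordering the pair. Then $s$ is a section of $\xi$. The maps $\tau_x+\tau_y$ and $\tau_x-\tau_y$, together with the base direction, identify the tangent bundle with $\mathbb R^6\oplus\xi$.

After perturbation, the zero set of $s$ is thus a closed stably framed 6-manifold. Its class
$$Z(s)\in\pi_6^s$$
is invariant under homotopies through admissible families.

**Proposition 3.1.** *Suppose $W$ has monodromy $F\in\mathcal P$ with end $f$. Suppose that, in the fibre over the base point, $s$ can be joined to the standard difference map through admissible maps. Then $Z(s)=\mu(\mathcal D[f])$.*

*Proof.* Insert the joining path and its reverse at the base point, and cut the circle open. We obtain admissible maps $s^t$ on $\mathbb R^5$, for $0\le t\le1$, with $s^0(x,y)=x-y$ and $s^1(x,y)=F(x)-F(y)$. Put
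$$S(t,m,r)(v)=\frac{s^t(m+rv,\,m-rv)}{2r}.$$
By admissibility, $S$ extends to a continuous map
$$[0,1]\times[-\infty,\infty]^5\times[0,\infty]\to V_5 .$$
It equals $\mathrm{odd}(\mathcal DF)$ on the face $t=1$. It lies in $G_5$ on $r=0$ and in $K_4$ on $h=-\infty$. On all other faces it is the identity.

Thus $[\partial S]\in\pi_6K_5$ maps to $\pm[\mathrm{odd}(\mathcal DF)]$ in the triad group. By Proposition 2.2, $\mu(\mathcal D[f])=\mathrm{ind}_*[\partial S]$.

The coordinates $(m,r,\pm v)\mapsto\{m+rv,m-rv\}$ identify the zero set in Lemma 2.1(a) with that of $s$. The framing in that lemma uses the standard framing of $\mathbb R^5$, whereas $Z(s)$ uses $\tau^t$. These agree up to the homotopy $\tau^{ut}$, $0\le u\le1$. This homotopy causes no problem at $t=0,1$, because there are no zeros there. ∎

We will also need a cut-and-paste identity. Let $M_0,M_1$ be stably framed manifolds with smooth functions $a$, having $0$ as a regular value. Suppose they are identified, together with their framings and functions, over $\{a<\epsilon\}$. Define their *difference* to be the hypersurface
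$$\{(x,r):r^2=a(x)\},\qquad x\in M_1\text{ for }r\ge0,\quad x\in M_0\text{ for }r\le0 .$$
It is the union of the two pieces $\{a\ge0\}$ along their common boundary, and it inherits a stable framing. If $M_0$ and $M_1$ are closed, then
$$[\text{difference}]=\pm([M_1]-[M_0]).\tag{3.1}$$
A bordism is given by $\{a(x)\le r^2\le R^2\}$ for large $R$. The same identity holds for manifolds with maps to a fixed space.

## 4. Borromean surgery

We now describe Watanabe's surgery at a single vertex, in a form that carries an explicit difference map.

Fix $i\in\{1,2\}$ and let $I=[0,1]$. Let $B$ be a point if $i=1$, and the circle $I/\partial I$ with coordinate $t$ if $i=2$. Write $z\in I^i$ as $z_1$ or $(z_1,t)$ respectively. Everything in this section is a family over $B$, and we usually omit $t$.

### 4.1 The model

In three parallel planes in the ball $D^3$, choose:

* a chord $J_1$;
* a chord $J_2$ if $i=1$, or an interior point $J_2$ if $i=2$;
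* an interior point $q_0$.

Then $D^3\setminus(J_1\cup J_2)\simeq S^1\vee S^i$. Let $p\colon I^i\to\operatorname{int}D^3\setminus(J_1\cup J_2)$ be a smooth map, equal to $q_0$ near $\partial I^i$, that represents the attaching map of the top cell of $S^1\times S^i$. It is nullhomotopic in $D^3\setminus J_1$ and in $D^3\setminus J_2$.

Let $\Delta$ be the triangle with barycentric coordinates $\lambda=(\lambda_1,\lambda_2,\lambda_3)$, edges $R_j=\{\lambda_j=0\}$, and vertex $o=R_1\cap R_2$. The two nullhomotopies and the convexity of $D^3$ give a smooth family $p_\lambda\colon I^i\to\operatorname{int}D^3$, all equal to $q_0$ near $\partial I^i$, such that
$$p_o\equiv q_0,\qquad p_\lambda=p\ \text{ for }\lambda\in R_3,\qquad p_\lambda(I^i)\cap J_j=\emptyset\ \text{ for }\lambda\in R_j,\ j=1,2 .$$

Put $D=I\times D^3$. The *tubes* $L_1,L_2,L_3\subset D$ are the products of $I$ with the closed $\delta$-neighbourhoods of $J_1,J_2,q_0$. Their meridians are spheres of dimensions $1,i,2$.

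Drag the $2\delta$-ball about $q_0$ by translation along the path $p_{(1-r)o+r\lambda}(z)$, $0\le r\le1$. Use the velocity field multiplied by a fixed bump function of radius $3\delta$ about the moving point. Doing this in each slice $\{z_1\}\times D^3$ gives a diffeomorphism of $D$. Let $k_\lambda$ be its inverse. We take $\delta$ small. Then $k_\lambda$ is the identity near $\partial D$, and $k_o=\mathrm{id}$. If $i=2$, every $k_\lambda$ is the identity at $t=0$.

Embed $D$ in $\mathbb R^4$, and extend $k_\lambda$ by the identity. Put
$$H=\overline{D\setminus(L_1\cup L_2\cup L_3)},\qquad E=\overline{\mathbb R^4\setminus H}.$$
Define an embedding $e\colon E\to\mathbb R^4$ to be the identity off $L_3$, and $(z_1,q)\mapsto(z_1,q+p(z)-q_0)$ on $L_3$. We call $L_3$ the *moving tube*. The same formulas define $e$ on a neighbourhood of $E$. By construction,
$$k_\lambda\circ e=\mathrm{id}\ \text{ near }L_j\text{ if }\lambda\in R_j,\quad\text{and near }\overline{\mathbb R^4\setminus D}\text{ for all }\lambda.\tag{4.1}$$

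Let $H'$ be the closure of $\mathbb R^4\setminus e(E)$. It is the exterior of a Borromean string link, or of a loop of string links if $i=2$. Replacing $H$ by $H'$ is the Borromean surgery. Since all our identities hold on neighbourhoods, we round corners without comment.

### 4.2 The difference map

Suppose we are given disjoint closed sets $C_1,C_2,C_3\subset\mathbb R^4$ with $L_j\subset C_j$. Choose smooth functions $w_j\colon\mathbb R^4\to[0,1]$ such that $w_j=0$ near $e(E\cap C_j)$, and such that at each point at most one $w_j$ differs from $1$. Set
$$\lambda_j(x,y)=\frac{w_j(x)w_j(y)}{\sum_l w_l(x)w_l(y)},\qquad \sigma(x,y)=k_{\lambda(x,y)}(x)-k_{\lambda(x,y)}(y).$$
The denominator is at least $1$, because two points can affect at most two of the three indices.

The map $\sigma$ is a nonsingular difference map. Its framing at $x$ is $d(k_\lambda)_x$ with $\lambda=\lambda(x,x)$. By (4.1),
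$$\sigma(ex,ey)=x-y\quad\text{near }E\times E .\tag{4.2}$$

Let $\lambda^j(x)\in R_j$ be obtained from $(w_1(x),w_2(x),w_3(x))$ by setting the $j$th entry to zero and normalizing. Put
$$N_j=\overline{D\setminus L_j},\qquad c_j(x)=k_{\lambda^j(x)}(x).$$
Then $c_j$ maps $H'$ to $N_j$, and equals $e^{-1}$ near $\partial H'$. For $x\in H'$ and $y\in E$,
$$\sigma(x,ey)=x'-y\ \text{ for some }x'\in D,\qquad\text{with }x'=c_j(x)\text{ if }y\in C_j.\tag{4.3}$$

Regard $H'$ as a total space over $B$, and form
$$\widehat H=H'\cup_\partial(B\times H).$$
This is a closed manifold of dimension $3+i$. It is stably framed as a difference, using the framing of $\sigma$ on $H'$ and the standard framing on $H$.

Extend $c_j$ to $\widehat H$ by the projection $B\times H\to H\subset N_j$. Let $\Sigma\subset\widehat H$ be $B\times H$, together with the fibre of $H'$ over $t=0$ if $i=2$. On $\Sigma$, all three maps $c_j$ are the projection to $H$.

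The space $N_j$ is homotopy equivalent to the meridian of $L_j$. Let $u_j$ be the resulting map from $\widehat H$ to that sphere. We use the same symbol for its stable cohomotopy class.

For a closed stably framed $n$-manifold $M$ and a stable cohomotopy class $x$ of degree $k$, write $\int_Mx\in\pi^s_{n-k}$ for evaluation on the fundamental class. If $x$ comes from a map $M\to S^k$, this is the framed bordism class of a regular fibre.

**Lemma 4.1.** *If $i=1$, then $\int_{\widehat H}u_j=0$ for each $j$.*

*Proof.* Let $N_j'=\overline{D\setminus e(L_j)}$, with the framing of $\sigma$ and the map $c_j\colon N_j'\to N_j$. Away from $H'$, these data agree through $e$ with the standard framing and the identity map of $N_j$. Close up both $N_j'$ and $N_j$ with a copy of $-N_j$. The difference of the resulting closed manifolds is $(\widehat H,c_j)$.

Deform $\lambda(x,x)$ and $\lambda^j(x)$ linearly to a constant $\lambda_0\in R_j$. Both lie in $R_j$ near $e(L_j)$. By (4.1), the framing and the map to $N_j$ therefore stay fixed near $\partial N_j'$.

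After the deformation, $k_{\lambda_0}$ is a framed diffeomorphism $N_j'\to N_j$ over $N_j$, compatible with the boundary identification. By (3.1), $(\widehat H,c_j)$ is framed nullbordant over $N_j$. ∎

**Lemma 4.2.** *For $i=1,2$ we have $\int_{\widehat H}u_1u_2u_3=\pm1$.*

*Proof.* The integral lies in $\pi_0^s=\mathbb Z$, so we can compute it in ordinary cohomology. Put
$$A=\bigl(D^3\setminus(J_1\cup J_2)\bigr)\cup_p D^{i+1}\simeq S^1\times S^i .$$

Define $\psi\colon\widehat H\to A$ as follows. On each half use projection to $D^3$, modified near the moving tube so that the side of that tube goes to its centre. The centre is $p(z)$ on $H'$ and $q_0$ on $B\times H$. Now insert a collar between the two halves. Over the side $S^2\times I^i$ of the tube, map this collar to the new cell $I^i\times[0,1]$ by projection. Elsewhere let $\psi$ be constant in the collar direction.

The preimage of the centre of the new cell is one meridian of $L_3$, and $\psi$ is transverse there. So $\psi$ pulls the top class of $A$ back to the Poincaré dual of that meridian. The class $u_3$ evaluates to $\pm1$ on this meridian.

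It remains to see that $\pm u_1,\pm u_2$ are the pullbacks of the two generators of $H^*(A)$. This is true on $\Sigma$. Moreover,
$$H^k(\widehat H,\Sigma)\cong H_{3+i-k}(\widehat H\setminus\Sigma)=0\qquad\text{for }k\le i,$$
since $\widehat H\setminus\Sigma$ has the homology of a wedge of circles and 2-spheres. This is Alexander duality if $i=1$. If $i=2$, the space is $\operatorname{int}H\times(0,1)$. Restriction to $\Sigma$ is therefore injective in the degrees $1$ and $i$ of $u_1$ and $u_2$. ∎

### 4.3 Extension to five dimensions

Put
$$U=\bigl(H\times(-\infty,2]\bigr)\cup\bigl(L_3\times[1,2]\bigr),\qquad\bar E=\overline{\mathbb R^5\setminus U}.$$
Let $\bar e\colon\bar E\to\mathbb R^5$ be $e\times\mathrm{id}$ on $L_3\times(-\infty,1]$ and the identity elsewhere. This is an embedding. Let $U'$ be the closure of the complement of its image.

Choose a cutoff $\chi(h)\in[0,1]$ that equals $1$ near $(-\infty,1]$ and $0$ near $[2,\infty)$. At $(x,h)$ consider the four 1-forms
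$$d(k_\lambda)_x\circ\mathrm{pr}_{\mathbb R^4},\qquad\lambda=\chi(h)\lambda(x,x)+(1-\chi(h))\,o .\tag{4.4}$$
By (4.1), and because $o\in R_1\cap R_2$, their pullbacks under $\bar e$ are $dx_1,\dots,dx_4$ near $\bar E$.

We allow $U$, $U'$, $\bar e$ and these forms to be transported by a diffeomorphism of $\mathbb R^5$ that has compact support in $\{h>0\}$ and preserves every vertical line. We call this a *change of heights*. The pullbacks are still $dx_1,\dots,dx_4$ afterwards.

Complete (4.4) to a framing $\tau$ by a 1-form $\beta$ with $\beta(\partial_h)>0$ and $\bar e^*\beta=dh$ near $\bar E$. We require $\beta=dh$ near $\{h\le0\}$, and also at $t=0$ if $i=2$. A partition of unity provides such a form.

**Lemma 4.3.** *There is an admissible difference map $s$ with end $\sigma$ and framing $\tau$ such that $s(\bar ex,\bar ey)=x-y$ near $\bar E\times\bar E$. For fixed $t$, every admissible map with this end and framing can be joined to the standard one through admissible maps.*

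*Proof.* The prescribed formulas near $\bar e(\bar E)^2$ and near $\{h,h'\le0\}$ agree by (4.2), and both induce $\tau$. Elsewhere, use $\frac12(\tau_x+\tau_y)(x-y)$ near the diagonal and $x-y$ away from it. Each formula differs from $x-y$ by a bounded amount. Patch them with a symmetric partition of unity.

For the second claim, contract $\lambda$ linearly to $o$ in the formulas for $\sigma$ and (4.4), and deform $\beta$ linearly to $dh$. The same patching, without the condition on $\bar E$, lifts this deformation to a path of admissible maps. Convexity completes the proof. ∎

## 5. Proof of Theorem A

### 5.1 The theta family

Choose three disjoint closed balls in the imaginary quaternions. Their products with the real axis are the *columns* $C_1,C_2,C_3$.

In the interior of $C_j$ place a Hopf link $A_j^1\cup A_j^2$ of round spheres, with their flat spanning discs. The dimensions of the spheres are $(1,2)$ for $j=1,2$ and $(2,1)$ for $j=3$.

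For each $i$, join $A_1^i,A_2^i,A_3^i$ by arcs to a common vertex. Keep the arcs otherwise disjoint from each other and from the discs. Outside the interiors of the columns, keep the arcs for $i=1$ in $\{\mathrm{Re}>0\}$ and those for $i=2$ in $\{\mathrm{Re}<0\}$. This is the usual decomposition of the theta graph into two linked Y-graphs.

Let $H_1,H_2$ be thin disjoint neighbourhoods of the two Y-graphs. Let $L_j^i\subset\operatorname{int}C_j$ be the handle attached to $H_i$ by thickening the spanning disc of $A_j^i$. Then $D_i=H_i\cup\bigcup_jL_j^i$ is a ball, in which the cocores of these handles form a trivial string link.

So $D_i$ with its tubes is a copy of the model of §4 with parameter $i$. For $i=2$ we reverse the numbering of the tubes. The moving tubes are thus $L_3^1$ and $L_1^2$. We attach the index $i$ to all objects of §4. By construction:
$$\text{if }x\in D_1,\ y\in D_2\text{ and }x-y\in(-\infty,0],\text{ then }x,y\text{ lie in the interior of one column.}\tag{5.1}$$

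The two moving tubes lie in different columns. We can therefore change heights for $U_1$ so that the level $1$ rises above $2$ over $L_3^1$, and the level $2$ falls below $1$ over $L_1^2$. Then
$$U_1\cap U_2=\emptyset .$$

For $a,b\in\{0,1\}$, form $W_{ab}\to S^1$ from $S^1\times\mathbb R^5$ by replacing $U_1$ with $U_1'$ if $a=1$, and $U_2$ with the family $U_2'$ if $b=1$. The bundles $W_{00}$, $W_{10}$ and $W_{01}$ are products, the last two through $\bar e_1$ and $\bar e_2$.

The bundle $W_{11}$ agrees with $W_{10}$ at $t=0$. Isotopy extension trivializes the family $U_2'$ over $0\le t\le1$, relative to its boundary and as a product on $\{h\le0\}$. Thus $W_{11}$ has a monodromy $F\in\mathcal P$. Let $f$ be its end. We will prove that $\mu(\mathcal D[f])=\nu^2$.

### 5.2 Compatible difference maps

Let $s_{00}$ be standard, and let $s_{10}$ and $s_{01}$ be given by Lemma 4.3.

On $W_{11}$, use $s_{10}$ for pairs avoiding $U_2'$ and $s_{01}$ for pairs avoiding $U_1'$. These prescriptions hold on neighbourhoods, and both are standard where they overlap. It remains to define $s_{11}$ on $U_1'\times U_2'$, since antisymmetry then defines it on $U_2'\times U_1'$. The only difficulty is that its end must be nowhere zero on $H_1'\times H_2'$.

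The ends $\sigma_1$ and $\sigma_2$ define a map $\widehat\sigma$ to $\mathbb R^4\setminus0$ on
$$\Lambda=(\widehat H_1\times\Sigma_2)\cup(\Sigma_1\times\widehat H_2)\subset\widehat H_1\times\widehat H_2 .$$
The two meridians in each column have dimensions adding to three. So we have maps
$$g_j=u_j^1\wedge u_j^2\colon\widehat H_1\times\widehat H_2\to S^3 .$$

**Lemma 5.1.** *The map $\widehat\sigma$ extends to a map $\widehat H_1\times\widehat H_2\to\mathbb R^4\setminus0$ homotopic to the pointwise quaternionic product $g_1g_2g_3$.*

*Proof.* Let $\kappa\colon\mathbb R^4\setminus0\to S^3$ be homotopic to radial projection, and equal to $1$ outside a narrow cone about the negative real axis. By (5.1) and compactness, we may choose the cone so that, for distinct $x\in D_1$ and $y\in D_2$,
$$\kappa(x-y)\ne1\ \Longrightarrow\ x,y\text{ lie in the interior of one column.}\tag{5.2}$$

Define $\gamma_j\colon N_j^1\times N_j^2\to S^3$ by
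$$\gamma_j(x,y)=\begin{cases}\kappa(x-y)&\text{if }x,y\in C_j,\\ 1&\text{otherwise.}\end{cases}$$
This makes sense because $N_j^i\cap C_j=H_i\cap C_j$ and $H_1\cap H_2=\emptyset$. It is continuous by (5.2).

Its degree on $A_j^1\times A_j^2$ is the linking number $\pm1$. By Hopf's theorem, $\gamma_j$ is homotopic to the smash product of the equivalences from $N_j^1$ and $N_j^2$ to spheres. Hence $\gamma_j\circ(c_j^1\times c_j^2)\simeq g_j$.

On $\Lambda$ we claim the exact equality
$$\kappa\,\widehat\sigma(x,y)=\prod_{j=1}^3\gamma_j\bigl(c_j^1(x),c_j^2(y)\bigr).\tag{5.3}$$
Suppose $y\in\Sigma_2$, and identify $y$ with its projection to $H_2$. If $y$ lies in no column, both sides equal $1$ by (4.3) and (5.2). If $y\in C_j$, the factors other than the $j$th equal $1$. Both sides then equal $\kappa(c_j^1(x)-y)$, again by (4.3) and (5.2). The case $x\in\Sigma_1$ is symmetric.

The right side of (5.3) is defined on all of $\widehat H_1\times\widehat H_2$. The lemma follows from the homotopy extension property. ∎

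Use this extension as the end of $s_{11}$ on $H_1'\times H_2'$, adjusting it in a collar to match the values already prescribed. Extend $s_{11}$ over the rest of $U_1'\times U_2'$ by Tietze's theorem, keeping $s_{11}(x,y)-(x-y)$ bounded. Then $s_{11}$ is admissible.

At $t=0$, the map $s_{11}$ has the same end and framing as $s_{10}$. Lemma 4.3 and Proposition 3.1 therefore give
$$Z(s_{11})=\mu(\mathcal D[f]),\qquad Z(s_{00})=Z(s_{10})=Z(s_{01})=0 .\tag{5.4}$$

### 5.3 Localization

**Lemma 5.2.** *Regard $\widehat\sigma$ as a map to $S^3$. Then*
$$Z(s_{11})-Z(s_{10})-Z(s_{01})+Z(s_{00})=\int_{\widehat H_1\times\widehat H_2}[\widehat\sigma].$$

*Proof.* Make $s_{10}$ and $s_{01}$ transverse to zero off the diagonal before constructing $s_{11}$, and then do the same for $s_{11}$. Perturb each only where it is not prescribed by the earlier maps. The four framed zero sets then agree wherever the four constructions agree.

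Choose smooth functions $\alpha_i\colon\mathbb R^5\to[-1,1]$ with $U_i=\{\alpha_i\ge0\}$ and $0$ a regular value, such that $\alpha_1+1$ and $\alpha_2+1$ have disjoint supports. Extend $\alpha_i$ positively over the interior of $U_i'$. For an unordered pair put
$$a_i\{x,y\}=\alpha_i(x)+\alpha_i(y)+1 .$$
For small $\epsilon$, the $i$th surgery changes nothing on $\{a_i<\epsilon\}$. The set $\{a_1\ge0,\ a_2\ge0\}$ consists of the pairs with one point in $U_1$ or $U_1'$ and the other in $U_2$ or $U_2'$. Such a pair has a preferred order, so $\xi$ is trivialized there.

After a small change of the $\alpha_i$, the cuts along $a_1=0$ and $a_2=0$ are transverse. Apply (3.1) first with $a_1$ and then with $a_2$. The alternating sum becomes the class of the zero set of the map
$$\widehat s\colon\widehat U_1\times\widehat U_2\to\mathbb R^5,\qquad\widehat U_i=U_i'\cup_\partial(B_i\times U_i),$$
assembled from the four maps $s_{ab}$.

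The ambient framing is the product of the stable framings of $\widehat U_1$ and $\widehat U_2$. Indeed, $(\tau_x+\tau_y,\tau_x-\tau_y)$ differs from $(\tau_x,\tau_y)$ by a constant matrix. Also $a_1=\alpha_1(x)$ and $a_2=\alpha_2(y)$ on the region concerned, so the two differences are formed in separate factors.

The manifold $\widehat U_i$ has a cylindrical end $\widehat H_i\times(-\infty,0]$. Extend its coordinate $h$ to a smooth function that is positive elsewhere. Normalize $\widehat\sigma$ to have unit length, and arrange that $-1$ is a regular value. Put
$$s'(x,y)=\bigl(\chi\,\widehat\sigma(x,y)+(1-\chi),\ h(x)-h(y)\bigr),$$
where $\chi$ is a function of $\max(h(x),h(y))$ that decreases from $1$ to $0$ on $[-2,-1]$.

The linear homotopy from $\widehat s$ to $s'$ has compact zero set. At a zero, the last coordinate bounds $|h(x)-h(y)|$, and there are no zeros with both heights below $-2$.

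The zeros of $s'$ are given by $h(x)=h(y)$, $\chi=\frac12$ and $\widehat\sigma=-1$. They form the framed manifold $\widehat\sigma^{-1}(-1)$. ∎

### 5.4 The computation

The reduced stable cohomotopy group of $S^3\times S^3$ in degree three is $\mathbb Z\oplus\mathbb Z\oplus\pi_3^s$. The last component of quaternion multiplication is its Hopf construction. So for any two maps $g,g'$ from a space to $S^3$,
$$[gg']=[g]+[g']\pm\nu[g][g'] .$$
Put $x_j=[g_j]=u_j^1\times u_j^2$. Applying this formula twice and using Lemma 5.1,
$$[\widehat\sigma]=\sum_jx_j+\sum_{j<l}\pm\nu\,x_jx_l\ \pm\ \nu^2x_1x_2x_3 .$$

We integrate term by term over $\widehat H_1\times\widehat H_2$.

* By Lemma 4.1, $\int x_j=\pm\int u_j^1\cdot\int u_j^2=0$.
* For $j<l$, we have $\int x_jx_l=\pm\int u_j^1u_l^1\cdot\int u_j^2u_l^2$. The degrees of these two factors are the dimensions of the two spheres in the remaining column. So one factor lies in $\pi_1^s$. Since $\nu\,\pi_1^s\subset\pi_4^s=0$, these terms contribute zero.
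* By Lemma 4.2, $\int x_1x_2x_3=\pm1$.

Together with (5.4) and Lemma 5.2, this gives
$$\mu(\mathcal D[f])=\nu^2\neq0 .$$

### 5.5 Identification with $\theta$

The construction of $f$ is a theta-graph surgery. To avoid comparing conventions, we identify it using (H3).

The diffeomorphism $f$ is supported in $e_1(H_2)$. Up to isotopy, it is the restriction of the final map of an ambient isotopy of $H_2\cup L_1^2$, fixed near the boundary, which drags the tube $L_1^2\cong I\times D^3$ around a loop.

Take a thin collar $S^2\times I\times[0,\epsilon]$ of the side of this tube, just outside $H_2$. It lies in $E_1\cap C_1$, where $e_1$ is the identity. It is therefore a tubular neighbourhood of an unknotted 2-sphere in the copy of $\mathbb R^4$ on which $f$ acts.

Surgery on this sphere replaces the collar by $D^3\times S^1$. The resulting manifold contains $H_2\cup L_1^2$, with $L_1^2$ as a segment of $D^3\times S^1$. Extend the ambient isotopy by the identity. It moves the framed circle around a loop, and reversing the surgery recovers $f$.

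By (H3), $[f]$ is $0$ or $\theta$. Since $\mu(\mathcal D[f])\neq0$, we have $[f]=\theta$. As $2\theta=0$, the maps $\mu\mathcal D$ and $\mu$ split off the summands generated by $\theta$ and $\mathcal D\theta$. This proves Theorem A. ∎

## 6. Other 4-manifolds

Let $X$ be closed, connected and oriented, and put $Y=\mathrm{Top}(4)/O(4)$. Pull back the fibration $BO(4)\to B\mathrm{Top}(4)$ along $X\to BSO(4)\to B\mathrm{Top}(4)$. The result has fibre $Y$ and a canonical section. Let $\Gamma(X)$ be its space of sections. Sections that are canonical outside a ball give a map
$$\iota_X\colon\pi_5Y\to\pi_1\Gamma(X).$$

**Lemma 6.1.** *If $\mu(y)\ne0$, then $\iota_X(y)$ is nontrivial.*

*Proof.* Suppose $\iota_X(y)$ is trivial. A nullhomotopy gives a section over the complement of an open 6-ball in $X\times S^2$. This section is canonical on $X\times\{\mathrm{pt}\}$ and represents $\pm y$ on the boundary of the ball.

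Consider the fibrewise Postnikov tower of the universal fibration over $BSO(4)$. By (H4), its fourth stage has fibre $K(\mathbb Z/2,3)$. This stage has a section, so it is the product $BSO(4)\times K(\mathbb Z/2,3)$.

The next $k$-invariant has degree six and coefficients in $\pi_5Y$, and it vanishes on the section. After applying $\mu$ to the coefficients, it is therefore a linear combination of
$$\zeta^2,\qquad Sq^2Sq^1\zeta,\qquad w_2\,Sq^1\zeta,\qquad w_3\,\zeta,$$
where $\zeta$ is the fundamental class of $K(\mathbb Z/2,3)$.

Our section extends over the ball in the fourth stage. By obstruction theory, this linear combination evaluates on $[X\times S^2]$ to $\mu(y)$.

The class $\zeta$ pulls back to the product of some $a\in H^1(X;\mathbb Z/2)$ with the generator of $H^2(S^2;\mathbb Z/2)$. So the four classes evaluate to $0$, $a^4[X]$, $w_2a^2[X]$ and $w_3a[X]$. Since $X$ is oriented, the Wu formulas give
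$$a^4=Sq^1(a^3)=0,\qquad w_2a^2=a^4=0,\qquad w_3a=Sq^1(w_2a)+w_2a^2=0 .$$
Thus $\mu(y)=0$, a contradiction. ∎

We recall the derivative map of smoothing theory,
$$\delta\colon\pi_1(\mathrm{Homeo}\,X,\mathrm{Diff}\,X)\to\pi_1\Gamma(X).$$
Choose a Riemannian metric. Let $\varepsilon_m\colon T_mX\to X$ be the exponential map, precomposed with a fixed radial shrinking that makes it an embedding.

Consider the space of paths of topological embeddings $T_mX\to X$ that start at $\varepsilon_m$ and end at a smooth embedding. We give the endpoint the $C^\infty$ topology. By shrinking into charts and Kister's theorem [Ki], this space is weakly equivalent to the homotopy fibre $\Omega Y$ of $G_4\to T_4$.

As $m$ varies, these spaces model the fibrewise loop space of our fibration. An isotopy $(f_t)$ from the identity to a diffeomorphism gives the section $m\mapsto(f_t\varepsilon_m)_t$. This defines $\delta$.

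**Proof of Theorem B.** By extending by the identity to the double, we may assume $X$ is closed.

The map $\delta$ is natural for open inclusions. So on the Alexander isotopy of $f\in\mathrm{Diff}_c(\mathbb R^4)$, its value is $\iota_X$ of the corresponding class for $\mathbb R^4$.

On $\mathbb R^4$ we may take $\varepsilon_m(v)=m+v$, with sections tending to the canonical one at infinity. Move the centre of the Alexander isotopy linearly from $0$ to $m$. After subtracting $m$, the path at $m$ becomes
$$v\longmapsto t\bigl(f(m+v/t)-m\bigr)=\mathcal Df(m,1/t)(v)+t\bigl(f(m)-m\bigr).$$
The last term can be removed by a linear homotopy.

Hence $\delta$ sends the Alexander isotopy of $\theta_X$ to $\iota_X(\pm\mathcal D\theta)$. This is nontrivial by Theorem A and Lemma 6.1. The last assertion follows from the exact sequence of the pair. ∎

**Proof of Theorem C.** Suppose $\theta_X$ were smoothly isotopic to the identity. Its Alexander isotopy would then close up to a loop in $\mathrm{Homeo}\,X$ on which $\delta$ is nontrivial. We show that $\delta$ vanishes on every loop $(f_t)$, using the universal cover as in Farrell–Hsiang [FH].

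Lift the loop to homeomorphisms $\tilde f_t$ of $\widetilde X$, with $\tilde f_0=\mathrm{id}$. They commute with deck transformations, so their displacement is uniformly bounded.

The map $\tilde f_1$ is a deck transformation. Its displacement function is convex and bounded, hence constant. It is therefore a translation of a Euclidean factor of $\widetilde X$ [BH, Theorem II.6.15].

For $m\in\widetilde X$ put
$$\psi_{t,m}=\exp_m^{-1}\circ\tilde f_t\circ\exp_m .$$
Since $\exp_m^{-1}$ is 1-Lipschitz, these homeomorphisms of $T_m\widetilde X$ have uniformly bounded displacement. The map $\psi_{1,m}$ is a translation. The family is equivariant, so it descends to $m\in X$.

Lifting paths of embeddings to $\widetilde X$ and applying $\exp_m^{-1}$ is a fibrewise weak equivalence on the path spaces above. It turns our section into the path $(\psi_{t,m})_t$, precomposed with the radial shrinking.

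The Alexander deformation $v\mapsto u\,\psi_{t,m}(v/u)$, as $u$ decreases from $1$ to $0$, contracts this path to the constant path. It is continuous in $m$. Its endpoint at $t=1$ remains a translation, and so remains smooth. Thus $\delta$ vanishes on the loop, a contradiction. ∎
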